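\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\def\F{{\mathbb F}}
\def\Fb{\overline{\mathbb F}}
\def\cP{{\cal P}}
\def\cR{{\cal R}}
\def\fp{{\mathfrak p}}
\def\fj{{\mathfrak j}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cost}{cost}

\title{Deterministic Algorithms for Weighted Matrix Completion\\
with Matrices of Small Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ivanyos, Karpinski and Saxena showed how to maximize the rank of
$B_0+x_1B_1+\cdots+x_nB_n$ deterministically when $B_1,\ldots,B_n$ have rank
one. We consider the weighted form of this problem. The $B_i$ have entries in
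$\F[t]$, and the assignment has to minimize the power of $t$ that divides all
minors of a given size. We solve it for arbitrary matrices $B_1,\ldots,B_n$ of
rank at most $k$, over every field with more than $k$ elements. The algorithm is
deterministic, and it takes quasi-polynomial time for $k$ up to any fixed power of
the logarithm of the input size. In particular it finds the Smith form of the
symbolic matrix at $t=0$, and it solves the weighted Edmonds problem for these
matrices when the weights are polynomially bounded.

For fixed $k$ we also give a polynomial time algorithm. It handles the invariant
factors that are units, together with any fixed number of further ones, and over
large enough fields it does not need to know the generators of small rank. Both
algorithms are greedy. That they cannot get stuck is proved by valuation theory.
\end{abstract}

\section{Introduction}

Let $A=B_0+x_1B_1+\cdots+x_nB_n$, where the $B_i$ are $m\times m$ matrices over a
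field $\F$. {\em Matrix completion} asks for a point $a\in\F^n$ at which $A(a)$
has maximum rank. Over a large field a random point will do, but a deterministic
polynomial time algorithm would imply circuit lower bounds \cite{ki04}. Extending
results of Lov\'asz \cite{l89} and Geelen \cite{g99}, Ivanyos, Karpinski and
Saxena \cite[Theorem 1.1]{iks10} gave such an algorithm, over any field, for
$B_1,\ldots,B_n$ of rank one. Ivanyos, Karpinski, Qiao and Santha \cite{ikqs15}
showed that the rank one generators need not be known if $|\F|>m$.

\smallskip
{\bf Weighted completion: }
From now on the $B_i$ have entries in $\F[t]$, of degree at most $\Delta$. For
$f\in\F[t][x]$ let $\ord f$ be the exponent of the highest power of $t$ dividing
$f$, with $\ord 0=\infty$. Let $\delta_r(A)$ be the least order of an $r\times r$
minor of $A$. The differences $\delta_r-\delta_{r-1}$ are the exponents in the
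Smith form of $A$ at $t=0$. Always $\delta_r(A(a))\ge\delta_r(A)$, and we call
$a\in\F^n$ {\em $r$-optimal} if equality holds. If $\Delta=0$ and $r$ is the rank
of $A$, then an $r$-optimal point is a maximum rank completion.

The {\em weighted Edmonds problem} (see Hirai \cite{h26}) is a special case. There
the $B_i$ are constant, the variable $x_i$ has an integer weight $c_i$, and one
asks for the largest weight of a monomial occurring in a minor. Put $c_0=0$ and
$C=\max_i c_i$, and replace $B_i$ by $t^{C-c_i}B_i$. The largest weight occurring
in an $r\times r$ minor is then $rC-\delta_r(A)$.

Deterministic polynomial time algorithms for the weighted problem are known for
matrices of rank one \cite{m00,h19}, for skew-symmetric matrices of rank two
(Iwata and Kobayashi \cite{ik22}), and for generic partitioned matrices with
$2\times2$ blocks (Iwamasa \cite{i24}, building on \cite{hi22}). The
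noncommutative relaxation is also tractable \cite{h19}, and it approximates the
optimum within a factor of two \cite{h26}. Our main result assumes nothing about
the $B_i$ except a bound on their rank.

\begin{theorem}\label{thm-1}
Suppose that $B_1,\ldots,B_n$ have rank at most $k$ and that $|\F|>k$. For every
$r$, the number $\delta_r(A)$ and an $r$-optimal point can be found
deterministically in
\[
(\Delta+1)^{O(1)}\cdot 2^{(k\log(m+n))^{O(1)}}
\]
field operations. If $|\F|>km$, one point that is $r$-optimal for all $r$ can be
found within the same bound.
\end{theorem}

The matrix $B_0$ is arbitrary. The condition $|\F|>k$ is necessary: the diagonal
matrix with entries $x-a$ ($a\in\F$) is singular at every point of $\F$.

\smallskip
{\bf Polynomial time and unknown generators: }
For fixed $k$ we can do better in an initial range of values of $r$.

\begin{theorem}\label{thm-2}
Fix $k$ and $d$. Suppose that the span of $B_1,\ldots,B_n$ over the algebraic
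closure $\Fb$ is spanned by (unknown) matrices of rank at most $k$, and that
$|\F|>m$. Let $\rho$ be the rank of the symbolic matrix $A$ modulo $t$. For every
$r\le\rho+d$, the number $\delta_r(A)$ and an $r$-optimal point can be found
deterministically in $poly(m,n,\Delta)$ field operations. If $B_1,\ldots,B_n$
themselves have rank at most $k$, then $|\F|>k$ is enough.
\end{theorem}

The completion theorems of \cite{iks10,ikqs15} are the case $k=1$, $\Delta=0$.
The exponent in Theorem~\ref{thm-2} depends only on $k$ and $d$. It comes from a
compactness argument, and we give no explicit bound for it. We have not been able
to obtain polynomial time for all $r$.

\smallskip
{\bf Methods: }
As in Geelen's algorithm \cite{g99}, and in the approximation results
\cite{bjp18,h26}, we change a few variables at a time. The quantity that we
improve is a lattice, which records the orders of polynomials in the entries of
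$A^{-1}$. If a local optimum is not global, then one of these polynomials has a
dominant monomial in many variables. Ruling out such monomials is an idea of
Shpilka and Volkovich \cite{sv15}. Our basic tool, Lemma~\ref{lem-support}, is a
valued form of rank concentration after a generic shift \cite{ass13} and of the
cone-closed bases of \cite{fgs18}. In Section~\ref{sec-quasi} we combine it with a
smoothness theorem of Knaf and Kuhlmann \cite{kk05}. In Section~\ref{sec-poly} we
combine it with finite generation up to symmetry, in the spirit of \cite{hs12}.

\section{Norms, Types and Local Data}

\subsection{Preliminaries}

Logarithms are to base two, and $k\ge1$. As usual, we assume that an algorithm can
list as many distinct field elements as it needs. A finite field that is too small
is replaced by an extension of logarithmic degree, still denoted by $\F$. We return
to the original field by {\em rounding}. Suppose that $f$ has degree at most $e$ in
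each variable and $\ord f(a)=\ord f$. Then the coordinates of $a$ can be replaced,
one at a time, by elements of any given set of size $e+1$ without changing
$\ord f(a)$.

Let $K$ be an algebraic closure of $\F(t)$, with an extension $|\cdot|$ of the
$t$-adic absolute value. Its valuation ring $O$ contains $\Fb$ and has residue
field $\Fb$. Indeterminates are always adjoined to a valued field with the
{\em Gauss norm}: the absolute value of a polynomial is the largest absolute value
of a coefficient. An element is {\em integral} if its absolute value is at most
one, and a bar denotes reduction to the residue field. A finite dimensional space
$V$ of polynomials has an integral basis with linearly independent reductions.
These span the reduction $\bar V$.

Let $\theta,\theta'$ be tuples from valued extensions of a valued field $L$. They
have the {\em same type} over $L$ if $|Q(\theta)|=|Q(\theta')|$ for every
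polynomial $Q$ over $L$. They have the same type {\em up to degree $d$} if this
holds for $\deg Q\le d$. If $L$ is not mentioned then $L=K$. We write
$\partial^\alpha$ for Hasse derivatives.

\begin{fact}\label{fac-ind}
Let $V$ be a space of polynomials over a field $\Lambda$, generating a field of
transcendence degree at most $r$. From any set of variables one can delete at most
$r$ so that the rest, say $w$, are algebraically independent over $\Lambda(V)$.
For any such $w$, a basis of $V$ stays linearly independent over $\Lambda(w)$.
\end{fact}

For a vector $v\in\F[t][z]^N$ let $M(v)$ be the module over the local ring
$\F[t]_{(t)}$ generated by the coefficient vectors of the monomials in $z$. For a
linear form $\lambda$ over $K$, the maximum of $|\lambda|$ on $M(v)$ is
$|\lambda(v)|$. By elementary divisors, two nested modules of this kind are equal
if and only if all these maxima agree. Equality and membership are decided by
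linear algebra over $\F(t)$.

\begin{fact}\label{fac-chain}
A strictly increasing chain of $\F[t]_{(t)}$-modules, each generated by vectors of
degree at most $H$ in $\F[t]^N$, has at most $(N+1)(NH+1)$ members.
\end{fact}
\begin{proof}
While the rank is constant, the least order of a nonzero minor of maximal size
decreases at every step. It lies between $0$ and $NH$.
\end{proof}

\subsection{Local data}

Let $B_1,\ldots,B_n$ have rank at most $k$. Choose a nonsingular submatrix
$B_i[I,J]$ of maximal size whose determinant has least order. Let $C_i$ consist of
the columns $J$ of $B_i$, and let $R_i$ be $B_i[I,J]^{-1}$ times the rows $I$ of
$B_i$. After padding with zeros, $B_i=C_iR_i$ with $C_i\in O^{m\times k}$ and
$R_i\in O^{k\times m}$. For $T\subseteq[n]$ let $C_T$ and $R_T$ be the block row
and block column formed by the $C_i$ and the $R_i$ with $i\in T$. Assuming
$\det A\ne0$, put
\[
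G_T=R_TA^{-1}C_T,\qquad \theta_T=(\det A,\ \det A\cdot G_T).
\]
The $k^2|T|^2+1$ coordinates of $\theta_T$ are, up to sign, determinants of $A$ or
of $A$ with a border. So they are polynomials of degree at most $k$ in each $x_i$
and of total degree at most $m$.

For $U\subseteq T$ let $y_U$ be the vector with indeterminates $y_i$ in the
positions $i\in U$ and zeros elsewhere. Let $Y$ be block diagonal, with blocks
$y_iI_k$ for $i\in U$ and $0$ for $i\in T\setminus U$. The usual update formulas
give
\begin{equation}\label{eqn-flow}
\det A(x+y_U)=\det A\cdot\det(I+G_TY),\qquad G_T(x+y_U)=(I+G_TY)^{-1}G_T,
\end{equation}
and, for $T=U$ and $\Phi(H,y):=Y(I+HY)^{-1}$,
\begin{equation}\label{eqn-wood}
A(x+y_U)^{-1}=A^{-1}-A^{-1}C_U\,\Phi(G_U,y)\,R_UA^{-1}.
\end{equation}

Our algorithms maintain a {\em base}. This is a vector $\xi\in\Fb[z]^n$ of
polynomials in some parameters $z$, with $\det A(\xi)\ne0$. We write
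$\xi^S=\xi+y_S$. For a polynomial $g$ the number $|g(\xi^S)|$ is nondecreasing in
$S$, and it equals $|g|$ for $S=[n]$.

\subsection{Two lemmas on types}

The first lemma makes equality of types a finite condition.

\begin{lemma}\label{lem-degree}
Let $\theta\in L[w,y]^D$, and suppose that $\theta'=\theta|_{y=0}$ has degree at
most $e\ge1$ in each variable. If $\theta$ and $\theta'$ have the same type over
$L$ up to degree $d_0=D!\,(2e)^D$, then they have the same type over $L$.
\end{lemma}
\begin{proof}
Let $r$ be the transcendence degree of $L(\theta)$ over $L$. The reductions of the
integral elements of $L[\theta]$ form a domain $\cR$ of transcendence degree at
most $r$ over $\bar L$. We must show that the map $\pi$ which sets $y=0$ is
injective on $\cR$. Let $V=\{Q(\theta):\deg Q\le d_0\}$. By assumption $\pi$ is
injective on $\bar V$, so $\dim\pi\bar V=\dim V\ge d_0^r/r!$. If $\pi$ has a kernel
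on $\cR$, then $\pi\cR$ has transcendence degree at most $r-1$. By
Fact~\ref{fac-ind}, $\dim\pi\bar V\le(ed_0+1)^{r-1}$. Together these give
$d_0\le r!\,(2e)^{r-1}$, which is false.
\end{proof}

Call a list $w_1,\ldots,w_N\in L[y_1,\ldots,y_u]$ {\em stationary} if, for new
indeterminates $s$, the $L(s)$-span of the $w_j(y+s)$ is spanned by a list
$w_1',\ldots,w_N'$ whose array of coefficients has the same type as that of
$w_1,\ldots,w_N$.

\begin{lemma}\label{lem-support}
Let $w_1,\ldots,w_N$ be stationary, and let $c_\kappa\in L^N$ be the vector of
their coefficients at $y^\kappa$. Let $q$ be a power of the characteristic $p$, or
$q=\infty$ in characteristic zero. There is a set $\Gamma$ in the box $[0,q)^u$
such that:
\begin{itemize}
\item[1)] every $c_\alpha$ with $\alpha$ in the box is a combination of the
$c_\kappa$, $\kappa\in\Gamma$, with integral coefficients;
\item[2)] every $\kappa\in\Gamma$ has at most $\log N$ nonzero entries;
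\item[3)] if $q\in\{p,\infty\}$, these entries are less than $N$.
\end{itemize}
Property 1) holds, with the same $\Gamma$, for every array of the same type.
\end{lemma}
\begin{proof}
All exponent vectors below lie in the box. Fix a degree-compatible monomial order
$\prec$. Call $\alpha$ {\em redundant} if there is a relation
\begin{equation}\label{eqn-red}
c_\alpha=\sum_\kappa\lambda_\kappa c_\kappa,\qquad
|\lambda_\kappa|\le1,\qquad |\lambda_\kappa|<1\ \text{ unless }\kappa\prec\alpha .
\end{equation}
Let $\Gamma$ consist of the other $\alpha$. By Nakayama's lemma it indexes a basis
of the module generated by the $c_\kappa$ over the valuation ring, which gives 1).
Consider the minors of maximal size on a basis of the rows of the array. Among the
sets of columns that maximize their absolute value, $\Gamma$ is the
lexicographically first. So $\Gamma$ depends only on the type of the array. By its
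definition it also depends only on the span of the $w_j$.

By stationarity we may therefore compute $\Gamma$ from the columns
$c_\kappa=(\partial^\kappa w_j(s))_j$ over $L(s)$. Apply the Hasse derivative of
order $a<q$ in $s_i$ to (\ref{eqn-red}). Hasse derivatives do not increase the
Gauss norm on $L(s)$. Also
$\partial_i^bc_\kappa=\binom{\kappa_i+b}{b}c_{\kappa+be_i}$, and the binomial
coefficient vanishes if $\kappa_i,b<q\le\kappa_i+b$. Hence, if $\alpha$ is
redundant and $\binom{\alpha_i+a}{a}\ne0$ in $\F$, then $\alpha+ae_i$ is redundant.
It follows that $\Gamma$ is closed under replacing an entry by zero. For
$q\in\{p,\infty\}$ it is closed under decreasing an entry. As $|\Gamma|\le N$, we
get 2) and 3).
\end{proof}

\section{Weighted Completion with Matrices of Small Rank}\label{sec-quasi}

\subsection{Local optima are global}

We need the following consequence of the work of Knaf and Kuhlmann.

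\begin{fact}\label{fac-smooth}
Let $K\subseteq E\subseteq K(z)$ be a field, with valuation ring $O_E$. Then $O_E$
is formally smooth over $O$. That is, if $\fj$ is an ideal of square zero in a
commutative $O$-algebra $\cR$, then every $O$-algebra homomorphism
$O_E\to\cR/\fj$ lifts to $\cR$.
\end{fact}
\begin{proof}
The residue extension of $K(z)/E$ has transcendence degree at most that of
$K(z)/E$. So the residue extension of $E/K$ has the same transcendence degree as
$E/K$. The value groups of $E$ and $K$ coincide, and $K$ is algebraically closed.
Under these conditions \cite[Theorem 3.4]{kk05} gives a transcendence basis $w$ of
$E/K$, with algebraically independent residues, such that $E$ lies in the absolute
inertia field of $K(w)$. Thus $O_E$ is a localization of an \'etale algebra over
the valuation ring of $K(w)$ \cite[Chapter X]{r70}. That ring is a localization of
$O[w]$.
\end{proof}

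Choose an integer $D=O((k\log 2m)^3)$ such that $k^2c^2+1\le D$, where
\[
u=\lfloor2\log D\rfloor+1,\qquad c=u\cdot(\lfloor2\log m\log D\rfloor+1).
\]
A base $\xi$ is {\em stable} if $\theta_T(\xi^W)$ and $\theta_T(\xi)$ have the same
type whenever $|T|\le c$ and $|W|\le u$.

\begin{proposition}\label{pro-quasi}
If $\xi$ is stable then $|\det A(\xi)|=|\det A|$.
\end{proposition}

For the proof we measure how many variables are needed to disturb a type. Let $q$
be the least power of the characteristic with $q\ge D$, or $q=\infty$ in
characteristic zero. If $q\notin\{p,\infty\}$ then $q<D^2$. An exponent vector
$\alpha$ is {\em admissible} if its entries are less than $\min(q,D^2)$. Put
\[
\varepsilon=\frac1{2\log D},\qquad \cost\alpha=\sum_i\alpha_i^\varepsilon .
\]
Each nonzero entry of an admissible vector contributes between $1$ and $2$ to the
cost. Let $\ell(T)$ be the least cost of an admissible $\alpha$ such that, for some
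polynomial $Q$ over $K$, the coefficient of $y^\alpha$ in $Q(\theta_T(\xi+y))$ has
absolute value greater than $|Q(\theta_T(\xi))|$. If there is no such $\alpha$,
put $\ell(T)=\infty$.

\begin{lemma}\label{lem-shrink}
Let $\xi$ be stable, $|T|+u\le c$ and $\ell(T)<\infty$. There is a set $U$ of size
$u$ with $\ell(T\cup U)\le2^{-\varepsilon}\ell(T)$.
\end{lemma}
\begin{proof}
Let $Q$ and $\alpha$ attain $\ell=\ell(T)$, and put $a=|Q(\theta_T(\xi))|$. By
stability $\alpha$ has more than $u$ nonzero entries. Let $U$ consist of $u$ of
their positions. Write $\alpha=\beta+\gamma$, with $\beta$ supported on $U$ and
$\gamma$ off $U$. Put $T'=T\cup U$, and suppose that
$\ell(T')>2^{-\varepsilon}\ell$.

{\em An approximation up to first order.} Let $\cR$ be the quotient of
$K(z)[y_i:i\notin U]$ by all monomials that do not divide $y^\gamma$. We norm it by
the largest coefficient; this norm is submultiplicative. Let $\fj$ be the ideal
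spanned by the monomials of cost greater than $2^{-\varepsilon}\ell$. By concavity,
\[
\cost(\alpha'+\alpha'')\ge2^{\varepsilon-1}(\cost\alpha'+\cost\alpha''),
\]
so $\fj^2=0$. Let $\eta=\theta_{T'}(\xi)$ and $E=K(\eta)$. Let $\eta'$ be the image
of $\theta_{T'}(\xi^{[n]\setminus U})$ in $\cR$.

By our supposition, for every polynomial $h$ the norm of $h(\eta')$ in $\cR/\fj$ is
at most $|h(\eta)|$. Hence $\eta\mapsto\eta'$ defines a homomorphism
$K[\eta]\to\cR/\fj$. It sends a nonzero element $b$ to $b(1+\nu)$, with $\nu$
nilpotent of norm at most one. So it extends to $E$ and does not increase norms.
Apply Fact~\ref{fac-smooth} to the unit ball of $\cR$, and extend scalars from $O$
to $K$. We obtain a $K$-algebra homomorphism $\varphi:E\to\cR$ which does not
increase norms and satisfies
\begin{equation}\label{eqn-first}
\varphi(\eta)\equiv\eta'\pmod\fj .
\end{equation}

{\em A relation among gradients.} Let $X=(X_0,X_1,\ldots)$ be indeterminates for
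the coordinates of $\theta_{T'}$, with $X_0$ standing for $\det A$. The formulas
(\ref{eqn-flow}) define a map $F_y(X)$, with coordinates in $K[X,X_0^{-1}][y_U]$,
such that
\[
\theta_{T'}(x+y_U)=F_y(\theta_{T'}(x)),\qquad F_{y+s}=F_y\circ F_s,\qquad
F_0=\mathrm{id}.
\]
Write $P(X;y)=Q(F_y(X))=\sum_\kappa P_\kappa(X)y^\kappa$. Stability gives
$|P_\kappa(\eta)|\le a$ for all $\kappa$.

Consider the polynomials $w_j(y)=(\partial P/\partial X_j)(\eta;y)$ over $E$; there
are at most $D$ of them. The Jacobian matrix of $F_s$ at $\eta$ is invertible. By
the chain rule, the $w_j(y+s)$ span the same space as the
$(\partial P/\partial X_j)(F_s(\eta);y)$. By stability $F_s(\eta)$ has the same
type as $\eta$. So the list $(w_j)$ is stationary, and Lemma~\ref{lem-support}
gives
\begin{equation}\label{eqn-grad}
\nabla P_\beta(\eta)=\sum_{\kappa\in\Gamma}\lambda_\kappa\nabla P_\kappa(\eta),
\qquad \lambda_\kappa\in O_E .
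\end{equation}
Every $\kappa\in\Gamma$ is admissible, and
$\cost\kappa\le2\log D<u\le\cost\beta$.

{\em The contradiction.} Put
$\psi=P_\beta-\sum_\kappa\varphi(\lambda_\kappa)P_\kappa\in\cR[X,X_0^{-1}]$.
Applying $\varphi$ to (\ref{eqn-grad}) shows that $\nabla\psi$ vanishes at
$\varphi(\eta)$. By (\ref{eqn-first}) and $\fj^2=0$,
\[
\psi(\eta')=\psi(\varphi(\eta))
=\varphi\Bigl(P_\beta(\eta)-\sum_\kappa\lambda_\kappa P_\kappa(\eta)\Bigr),
\]
which has norm at most $a$. For $\kappa\in\Gamma$, the coefficients of
$P_\kappa(\eta')$ are those of $Q(\theta_T(\xi+y))$ at the exponents
$\kappa+\gamma'$ with $\gamma'\le\gamma$. These exponents are admissible and cost
less than $\ell$, so $P_\kappa(\eta')$ has norm at most $a$. Hence $P_\beta(\eta')$
has norm at most $a$ as well. But its coefficient at $y^\gamma$ is the coefficient
of $y^\alpha$ in $Q(\theta_T(\xi+y))$, whose absolute value exceeds $a$.
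\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro-quasi}]
All exponent vectors of $\det A(\xi+y)$ are admissible and cost at most $m$. So
$|\det A(\xi)|<|\det A|$ would imply $\ell(\emptyset)\le m$. After
$\lfloor2\log m\log D\rfloor+1$ applications of Lemma~\ref{lem-shrink} we would
reach a set $T$ with $\ell(T)<1$. This is impossible.
\end{proof}

\subsection{Algorithm for finding a stable base}

Put $d_0=D!\,(2m)^D$. Multiply the coordinates of $\theta_T$ by the denominators of
the corresponding $R_i$, so that their coefficients lie in $\F[t]$. This does not
affect equality of types. Let $v_T$ be the vector of all monomials of degree at
most $d_0$ in these coordinates. It has at most $N=(d_0+1)^D$ entries, each of
degree $O((m+k)\Delta d_0)$ in $t$.

\smallskip\noindent
{\bf Input:} A matrix $A$ as in Theorem~\ref{thm-1}, with $\det A(0)\ne0$.\\
{\bf Output:} A stable base $\xi$, affine in at most $D$ parameters.\\
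{\bf Algorithm:}
\begin{itemize}
\item[0)] Set $\xi:=0$.
\item[1)] If $M(v_T(\xi^W))=M(v_T(\xi))$ for all $|T|\le c$ and $|W|\le u$, output
$\xi$.
\item[2)] Otherwise take a set $W$ for which this fails, and set $\xi:=\xi^W$. The
$y_i$ with $i\in W$ become new parameters.
\item[3)] While $\xi$ has $h>D$ parameters, find $a,b\in\F$ such that the
substitution $z_1=b-az_2-\cdots-a^{h-1}z_h$ changes none of the modules
$M(v_T(\xi))$, and apply it. Then return to Step 1.
\end{itemize}

\noindent
{\em Analysis of the algorithm:} The output is stable by Lemma~\ref{lem-degree}.
In each round no module shrinks and at least one grows. Thus $\det A(\xi)$ stays
nonzero, and Fact~\ref{fac-chain} bounds the number of rounds.

For Step 3, fix $T$ and let $V$ be the $K$-span of the entries of $v_T(\xi)$. The
field $\Fb(\bar V)$ has transcendence degree at most $D<h$. So the linear forms in
$z$ that are algebraic over it form a proper subspace. For all but at most $h$
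values of $a$, the form $\lambda=z_1+az_2+\cdots+a^{h-1}z_h$ lies outside this
subspace. Then a basis of $\bar V$, viewed as polynomials in $z_2,\ldots,z_h$, is
linearly independent over $\Fb(\lambda)$. A minor witnessing this is a polynomial
in $\lambda$ of degree at most $md_0N$. If $b$ is not a root of it, the
substitution is injective on $\bar V$. It then preserves all norms on $V$, and
hence the module. There are at most $(n+1)^c$ sets $T$, so a search through
$2^{(k\log(m+n))^{O(1)}}$ pairs $(a,b)$ succeeds.

The polynomials handled have at most $D+u$ variables besides $t$. Therefore the
total cost is within the bound of Theorem~\ref{thm-1}.

\begin{proof}[Proof of Theorem~\ref{thm-1}]
Let $A'$ be a square submatrix of $A$, and put $A''=A'+t^{m\Delta+1}I$. Then
$\det A''(0)\ne0$, so the algorithm and Proposition~\ref{pro-quasi} give
$\ord\det A''$. If this order exceeds $m\Delta$, then $\det A'=0$. Otherwise it
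equals $\ord\det A'$, and specializing the parameters of $\xi$ one at a time gives
a point at which it is attained.

Now run Gaussian elimination on $A$ over $\F(x)(t)$, always with a pivot of least
order. The minor formed by the first $r$ pivots has order $\delta_r(A)$. To choose
a pivot we only need the orders of the at most $m^2$ minors that border the current
one. So we obtain every $\delta_r(A)$, a minor attaining it, and a point attaining
the order of that minor. Rounding with $e=k$ moves this point to the original
field.

For the last assertion, pass a curve through the points found for the various $r$.
All but polynomially many points of the curve preserve the order of the product of
the chosen nonzero minors. Pick one, and round it with $e=km$.
\end{proof}

\section{Polynomial Time with Unknown Generators}\label{sec-poly}

In this section all bases satisfy $|\det A(\xi)|=1$. Let $\cP_d$ be the set of
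functions that are polynomials over $O$, of degree at most $d$, in the $x_i$, in
$\det A$ and in the entries of $A^{-1}$. Note that
$\partial^\alpha\cP_d\subseteq\cP_{d+|\alpha|}$. For $g\in\cP_d$ put
$\|g\|_S=|g(\xi^S)|$. Since $g\cdot(\det A)^d$ is a polynomial and
$\|\det A\|_S=1$, this number is nondecreasing in $S$.

Call $\xi$ {\em $R$-stable} if, for every $g\in\cP_R$, the Taylor coefficients of
$g\cdot(\det A)^R$ at $\xi$ of order at most $R^3$ have absolute value at most
$|g(\xi)|$.

\begin{proposition}\label{pro-poly}
For all $k$ and $d$ there is an $R$ with the following property. If the $\Fb$-span
of $B_1,\ldots,B_n$ is spanned by matrices of rank at most $k$, and $\xi$ is
$R$-stable, then $|g(\xi)|=|g|$ for all $g\in\cP_d$.
\end{proposition}

The statement is invariant under linear changes of the variables over $\Fb$. So in
the proof we assume that every $B_i$ with $i\ge1$ has rank at most $k$.

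A {\em defect of degree $d$ on $S$} is a function $g\in\cP_d$ with
$\|g\|_S>\|g\|_\emptyset$. Its {\em size} is $\|g\|_S\le1$. We make two
observations.
\begin{itemize}
\item[(A)] If $\xi$ is $R$-stable and $R\ge2k$, then there is no defect of degree
$R$ on a set of size at most $R$. Indeed, $g\cdot(\det A)^R$ has degree at most
$2kR$ in each variable.
\item[(B)] If the sizes of the defects of degree $d$ on $S$ have supremum $1$, then
one of them has size $1$. For suppose that none has. Among the polynomial
expressions of degree at most $d$ with coefficients in $\Fb$, those with
$\|\cdot\|_\emptyset<1$ form a subspace, on which $\|\cdot\|_S\le|t|$. On the
$O$-span of a complement both norms equal the largest coefficient. So every defect
has size at most $|t|$.
\end{itemize}

\subsection{Two lemmas on defects}

Let $\tau\in K$ with $0<|\tau|<1$. Two integral square matrices $H,H_0$ are
{\em $\tau$-close} if $H+\tau Z$ and $H_0+\tau Z$ have the same type, where $Z$ is
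a matrix of new indeterminates. The formula
\begin{equation}\label{eqn-thick}
|Q(H+\tau Z)|=\max_\nu|\tau|^{|\nu|}\,|\partial^\nu Q(H)|
\end{equation}
shows that the type of $H+\tau Z$ depends only on the type of $H$. It is also
unchanged if the entries of $H$ are moved by at most $|\tau|$.

The next lemma says that a defect which needs many variables causes a much larger
disturbance of the local data.

\begin{lemma}\label{lem-amplify}
Let $g\in\cP_d$ satisfy $\|g\|_{S\setminus\{i\}}<\|g\|_S$ for all $i\in S$, and let
$b\ge1$ be an integer with $|\tau|^b<\|g\|_S$. Let $U\subseteq S$ have size $u$,
where
\begin{equation}\label{eqn-u}
2^u>(k^2u^2+u+2)^{d+b}.
\end{equation}
If $G_U(\xi^U)$ has the same type as $H_0=G_U(\xi)$, then
$H=G_U(\xi^{S\setminus U})$ and $H_0$ are not $\tau$-close.
\end{lemma}
\begin{proof}
For a $ku\times ku$ matrix $G$, take all monomials of degree at most $d+b$ in the
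$y_i$ ($i\in U$), in $\det(I+GY)$ and in the entries of $\Phi(G,y)$. Multiply them
by $\det(I+GY)^{d+b}$. This gives a list $w(G)$ of fewer than $2^u$ polynomials in
$y_U$, whose coefficients are fixed polynomials in $G$.

Let $\Sigma$ be $Y$ with $s$ in place of $y$, and put $G^s=(I+G\Sigma)^{-1}G$. We
have
\begin{align*}
I+G(Y+\Sigma)&=(I+G\Sigma)(I+G^sY),\\
\Phi(G,y+s)&=\Phi(G,s)+(I+\Sigma G)^{-1}\Phi(G^s,y)(I+G\Sigma)^{-1}.
\end{align*}
So the translate of $w(G)$ by $s$ has the same span as $w(G^s)$. For $G=H_0+\tau Z$
we have
\[
G^s=H_0^s+\tau Z',\qquad Z'=(I+G\Sigma)^{-1}Z(I+\Sigma H_0)^{-1}.
\]
The reduction of $Z'$ is an invertible linear transform of $Z$, so the entries of
$Z'$ behave as new indeterminates. By assumption $H_0^s=G_U(\xi+s_U)$ has the type
of $H_0$. By (\ref{eqn-thick}), $G^s$ has the type of $G$. Hence $w(H_0+\tau Z)$ is
stationary.

Suppose that $H$ and $H_0$ are $\tau$-close, and put $\tilde H=H+\tau Z$. Apply
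Lemma~\ref{lem-support} with $q$ larger than all degrees. Every $\kappa\in\Gamma$
misses some variable, so
\begin{equation}\label{eqn-max}
|w|=\max_{i\in U}\,\bigl|w|_{y_i=0}\bigr|
\qquad\text{for all $w$ in the span of $w(\tilde H)$.}
\end{equation}

By (\ref{eqn-flow}) and (\ref{eqn-wood}), $g(\xi^S)$ is a polynomial of degree at
most $d$ in $y_U$, $\det(I+HY)$ and $\Phi(H,y)$. Its coefficients are integral and
free of $y_U$. With $\tilde\Phi=\Phi(\tilde H,y)$ we have
\[
I+HY=(I-\tau Z\tilde\Phi)(I+\tilde HY),\qquad
\Phi(H,y)=\tilde\Phi(I-\tau Z\tilde\Phi)^{-1}.
\]
Expand in powers of $\tau$. Each factor $\tau$ raises the degree in $\tilde\Phi$ by
one. So some $w$ in the span of $w(\tilde H)$ satisfies
\[
w\equiv\det(I+\tilde HY)^{d+b}\,g(\xi^S)\pmod{\tau^b}.
\]
The determinant and all denominators here are integral polynomials in $y_U$ with
unit constant term. Hence the congruence survives setting $y_i=0$. Since
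$|\tau|^b<\|g\|_S$, we get $|w|=\|g\|_S$ and $\bigl|w|_{y_i=0}\bigr|<\|g\|_S$ for
all $i\in U$. This contradicts (\ref{eqn-max}).
\end{proof}

Types entered this proof only through the minors of one array. So the lemma holds
with types taken up to a degree that is bounded in terms of $k,u,d,b$.

\begin{lemma}\label{lem-bound}
For every $u$ there is a number $d^+=d^+(k,u)$ such that, for all $U$ of size $u$,
all $S$ and all $\tau$, one of the following holds.
\begin{itemize}
\item[1)] There is a defect of degree $d^+$ on $S$ of size at least $|\tau|^{d^+}$.
\item[2)] There is a set $W\subseteq S$ of size at most $k^2u^2+1$ such that
$\|g\|_W=\|g\|_S$ for every $g\in O[G_U]$ with $\|g\|_S>|\tau|$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $D=k^2u^2+1$, $d_0=D!\,(2k)^D$ and $L=K(z)$. Let
$\theta=\theta_U(\xi^S)+\tau Z$, where $Z$ is a $D$-tuple of indeterminates. Let
$\mu_1,\ldots,\mu_N$ be the monomials of degree at most $d_0$ in $\theta$, and let
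$V\subseteq L[y_S,Z]$ be their span. Let $\omega$ be the largest absolute value of
an $N\times N$ minor of their coefficient matrix. The monomials in $Z$ alone give a
triangular minor, so $\omega\ge|\tau|^{d_0N}$.

By Fact~\ref{fac-ind} there is a set $W\subseteq S$ with $|W|\le D$ such that a
basis of $\bar V$ stays independent over $\bar L(y_{S\setminus W})$. Regard the
$\mu_j$ as polynomials in $y_W$ and $Z$. Then some $N\times N$ minor of their
coefficient matrix has absolute value $\omega$. The entries of this matrix are
Hasse derivatives of bounded order of polynomials in $\theta_U$. So the minor
equals $f(\xi^{S\setminus W})$ for some $f\in\cP_{d^+}$, where $d^+\ge d_0N$
depends only on $k$ and $u$.

If $|f(\xi)|<\omega$, then 1) holds. Otherwise setting $y_{S\setminus W}=0$ is
injective on $\bar V$. By Lemma~\ref{lem-degree}, $\theta$ then has the same type
as $\theta_U(\xi^W)+\tau Z$. Every $g\in O[G_U]$, times a power of $\det A$, is a
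polynomial in $\theta_U$ over $O$. Adding $\tau Z$ changes the value of such a
polynomial by at most $|\tau|$. This gives 2).
\end{proof}

\subsection{Proof of Proposition~\ref{pro-poly}}

Suppose that for some $k$ and $d$ there is a counterexample for every $R$. Form an
ultraproduct of these counterexamples along a nonprincipal ultrafilter. We use
sorts for the indices, the index sets, the sets $\cP_j$, and the valued fields $K$
and $K(z,y)$, and we keep the old notation. The ultraproduct is
$\aleph_1$-saturated \cite{ck90}. All degrees below are ordinary integers, and
``type'' keeps its meaning from Section~2.

By \L o\'s's theorem, observation (B) and Lemmas~\ref{lem-amplify} and
\ref{lem-bound} remain true. There is a defect of degree $d$ on the set $S_0$ of
all indices. By (A), there is no defect of any degree on a finite set.

\smallskip
{\bf A chain of defects: }
Put $d_1=d$. Given $d_j$, choose $u_j$ satisfying (\ref{eqn-u}) with $d_j$ and $j$
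in place of $d$ and $b$. Then choose $d_{j+1}>\max(d_j,d^+(k,u_j))$. Using (B),
choose in turn sizes $\sigma_1\le\sigma_2\le\cdots$, sets
$S_0\supseteq S_1\supseteq\cdots$ and functions $g_j$ such that:
\begin{itemize}
\item[(i)] every defect of degree $d_j$ on a subset of $S_{j-1}$ has size at most
$\sigma_j^{1/2}$;
\item[(ii)] $g_j$ is a defect of degree $d_j$ and size $\sigma_j$ on $S_j$, and no
proper subset of $S_j$ carries a defect of this degree and size.
\end{itemize}
Here subsets are internal, and $\sigma_j$ is chosen close to the supremum of the
available sizes. The process continues because $g_j$ is also a defect of degree
$d_{j+1}$. By (ii), $\|g_j\|_{S_j\setminus\{i\}}<\sigma_j$ for all $i\in S_j$.

Each $S_j$ is infinite. By Ramsey's theorem and saturation, $\bigcap_jS_j$ contains
an infinite sequence $J$ of distinct indices which is indiscernible over the
$\sigma_j$.

There are two cases. In {\em Case 1}, $\sigma_j=1$ for all large $j$, and we call an
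element $a$ {\em small} if $|a|<1$. In {\em Case 2}, $\sigma_j<1$ for all $j$, and
we call $a$ {\em small} if $|a|\le\sigma_j^{1/\nu}$ for some positive integers
$j,\nu$. In both cases the small elements of a valuation ring form a prime ideal.
Let $\fp$ be this ideal in $O$. The fraction field $\Lambda$ of $O/\fp$ is
algebraically closed.

\smallskip
{\bf Equations of bounded degree: }
For a finite set $U\subseteq J$, index the entries of $G_U$ by quadruples
$e=(i,a,i',a')$ with $i,i'\in U$ and $a,a'\in[k]$. Order them lexicographically,
using the order of $J$. Call $e$ a {\em leader} for $U$ if there is a polynomial
$Q_e$ over $O$ such that, at the point $G_U(\xi)$,
\[
Q_e\text{ is small},\qquad
\partial Q_e/\partial X_e\text{ is not small},\qquad
\partial Q_e/\partial X_{e'}\text{ is small for all }e'>e.
\]
Consider the ideal of the point $G_U(\xi)$ modulo small elements, over $\Lambda$.
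The leaders are the pivot positions of the span of the gradients of this ideal at
the point. By the Jacobian criterion their number is the height of the ideal. Hence
the other entries form a transcendence basis, modulo small elements.

A leader for $U$ is a leader for every larger set, with the same $Q_e$. Define the
{\em pattern} of $(e,U)$ to consist of $a$, $a'$, the order relation between $i$
and $i'$, and the numbers of elements of $U$ below, between and above $i$ and $i'$.
By indiscernibility and saturation, being a leader depends only on the pattern.
Moreover, the degree of $Q_e$ and a pair $(j,\nu)$ certifying that $Q_e$ is small
can be kept the same throughout a pattern. By Dickson's lemma there are only
finitely many minimal patterns of leaders. So there are integers $d_*$, $j_*$ and
$\nu_*\ge2$, {\em independent of $U$}, such that all $Q_e$ can be chosen of degree
at most $d_*$ and, in Case 2, with
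\[
|Q_e(G_U(\xi))|\le\sigma_{j_*}^{1/\nu_*}.
\]

Fix $j>\max(j_*,2\nu_*)$ with $d_j\ge d_*$ and, in Case 1, with $\sigma_j=1$. Fix
$U\subseteq J$ of size $u_j$. Put $H_0=G_U(\xi)$ and
$H=G_U(\xi^{S_j\setminus U})$. Then $|h(H)|\ge|h(H_0)|$ for every polynomial $h$.
We claim:
\begin{itemize}
\item[(a)] The values $Q_e(H_0)$ and $Q_e(H)$ are small. In Case 2 their absolute
values are at most $\sigma_j^{1/\nu_*}$.
\item[(b)] If $h$ is a polynomial over $O$ and $h(H)$ is not small, then
$|h(H)|=|h(H_0)|$.
\end{itemize}

In Case 1, (a) follows from (ii), because $S_j\setminus U$ is a proper subset of
$S_j$. The ideal of the reduction of $H$ lies in that of the reduction of $H_0$. It
contains the reductions of the $Q_e$, whose gradients are independent. So the two
prime ideals have the same height and are equal. This is (b).

In Case 2, (a) follows from (i). For (b), apply Lemma~\ref{lem-bound} to
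$S_j\setminus U$ with $|\tau|=\sigma_{j+1}^{1/(3d^+)}$. Its first alternative
contradicts (i) for $j+1$. The second gives (b), because $\tau$ is small and finite
sets carry no defects.

\smallskip
{\bf The two matrices are close: }
The determinant of $(\partial Q_e/\partial X_{e'})$, with $e,e'$ running over the
leaders, is not small at $H_0$. Hence it is not small at $H$. Apply Newton's lemma
in an algebraically closed valued extension, keeping the other entries fixed. By
(a) we get common zeros $\hat H$ and $\hat H_0$ of the $Q_e$ with
\[
|\hat H-H|\le|\tau|,\qquad |\hat H_0-H_0|\le|\tau|
\]
for a small $\tau\ne0$. In Case 2 we can take $|\tau|=\sigma_j^{1/(2\nu_*)}$. In
both cases $|\tau|^j<\sigma_j$.

We show that $\hat H$ and $\hat H_0$ have the same type. Let $\cal O$ be the
localization of $O_\fp[X]/(Q_e)_e$ at the prime ideal of the polynomials that are
small at $H_0$. The Gauss valuation ring over $O_\fp$ in the non-leading variables
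maps to $\cal O$. By the Jacobian condition, $\cal O$ is the localization of an
\'etale algebra over this ring at a prime above its maximal ideal. Such a
localization is a valuation ring with the same value group
\cite[Tag 0ASJ]{stacks}. Thus every nonzero element of $\cal O$ has the form
$c\,h/h'$, where $c\in O_\fp$ and $h,h'$ are polynomials over $O$ that are not
small at $H_0$. For any such $h$, (b) gives
\[
|h(\hat H)|=|h(H)|=|h(H_0)|=|h(\hat H_0)|.
\]
So evaluation at $\hat H$ and evaluation at $\hat H_0$ are defined on $\cal O$, and
they give the same absolute values.

It follows that $H$ and $H_0$ are $\tau$-close. Since $U$ carries no defect,
$G_U(\xi^U)$ has the type of $H_0$. This contradicts Lemma~\ref{lem-amplify},
applied to $g_j$ and $S_j$ with $b=j$, and proves
Proposition~\ref{pro-poly}. \qed

\subsection{Algorithm for finding an $R$-stable base}

Let $v$ be the vector of all monomials of degree at most $R$ in the $x_i$, in
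$\det A$ and in the entries of $A^{-1}$, each multiplied by $(\det A)^R$. It has
polynomially many entries, which lie in $\F[t][x]$ and have polynomially bounded
degree. Its definition does not involve the generators of small rank.

\smallskip\noindent
{\bf Input:} $A$ and a point $a_0\in\F^n$ with $\ord\det A(a_0)=0$.\\
{\bf Output:} An $R$-stable base with one parameter.\\
{\bf Algorithm:}
\begin{itemize}
\item[0)] Set $P:=\{a_0\}$.
\item[1)] Interpolate a curve $\xi(z)$ through the points of $P$. Let $M$ be the
$\F[t]_{(t)}$-module generated by the $v(a)$, $a\in P$.
\item[2)] If $M(v(\xi^W))\subseteq M$ for all $W$ of size at most $R^3$, output
$\xi$.
\item[3)] Otherwise take a set $W$ for which this fails. Specialize $z$ and $y_W$
in $\xi^W$ to obtain a point $a$ with $v(a)\notin M$. Add $a$ to $P$ and return to
Step 1.
\end{itemize}

\noindent
{\em Analysis of the algorithm:} By interpolation, $M(v(\xi^W))$ is generated by
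the values of $v(\xi^W)$ on a grid of polynomial size. So Steps 2 and 3 take
polynomially many operations. By Fact~\ref{fac-chain} there are polynomially many
rounds. The curve passes through $P$, so $|\det A(\xi)|=1$ and
$M\subseteq M(v(\xi))$. At termination the coefficient vectors of all Taylor
coefficients of $v$ at $\xi$ of order at most $R^3$ lie in $M$. Hence $\xi$ is
$R$-stable.

\begin{proof}[Proof of Theorem~\ref{thm-2}]
Assume $d\ge1$, and take $R$ from Proposition~\ref{pro-poly} for $k$ and $3d+1$. We
maintain a square submatrix $A'$, initially empty, and a point at which $\det A'$
has order zero. The hypothesis on the span passes to $A'$. Compute an $R$-stable
base $\xi$ for $A'$.

A minor obtained by adding at most $d$ rows and columns to $A'$ is $\pm\det A'$
times a minor of the Schur complement of $A'$. So it belongs to the set
$\cP_{3d+1}$ formed with $A'$. By Proposition~\ref{pro-poly} its order is attained
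at $\xi$, and therefore at a point of the curve that we find by trial.

If one added row and column give a minor of order zero, enlarge $A'$ and repeat.
Otherwise $A'$ has size $\rho$, and the current point is $r$-optimal for all
$r\le\rho$. The matrix $A'$ is invertible over the valuation ring of $\F(x)(t)$. So
for $1\le j\le d$ the number $\delta_{\rho+j}(A)$ is the least order of a
$j\times j$ minor of the Schur complement. We have computed these orders, together
with points attaining them. Rounding with $e=m$ finishes the proof. If the given
$B_i$ have rank at most $k$, we round with $e=k$ instead.
\end{proof}

\section{Concluding remarks}

The statement one would like is that, for fixed $k$, all the numbers $\delta_r(A)$
can be computed in polynomial time. Theorem~\ref{thm-1} falls short of this in
running time, and Theorem~\ref{thm-2} in range. Section~\ref{sec-poly} uses that
$A^{-1}$ is integral, which puts all defects on one scale. When $A$ has large corank
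modulo $t$, we do not know a substitute for that scale.

Our bounds count field operations. They give bit complexity bounds over finite
fields, but we have not analysed the growth of numbers over the rationals. The
bounds are polynomial in $\Delta$, which corresponds to weights written in unary.
For rank one and for skew-symmetric rank two, the known combinatorial algorithms
are much faster and allow weights in binary. It would be interesting to allow such
weights for every fixed rank.

\end{document}
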